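\documentclass[11pt, a4paper, reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,amsfonts}
\usepackage{hyperref}

\def \R {\mathbb{R}}
\def \A {\mathcal{A}}
\def \dist {\mathrm{dist}}
\def \diam {\mathrm{diam}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\title[The boundary Harnack inequality]{The boundary Harnack inequality in uniform domains\\ for the $p$-Laplacian and the infinity Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the boundary Harnack inequality for $p$-harmonic functions in uniform domains, in every dimension and for all $1<p\le\infty$, with a constant that stays bounded as $p\to\infty$. The result covers NTA domains and equations of $p$-Laplace type with measurable coefficients, and it follows from a bound for the quotient of two solutions that holds in every open set.
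\end{abstract}


\keywords{Boundary Harnack inequality; $p$-Laplacian; infinity Laplacian; uniform domain; NTA domain}

\subjclass[2020]{35J92, 35J94, 31C45, 35B51}

\maketitle

\section{Introduction}

A basic question in nonlinear potential theory is whether two positive $p$-harmonic functions that vanish on the same piece of a rough boundary must do so at the same rate. The expected answer is the boundary Harnack inequality
\begin{equation}\label{BHI}
\frac{u(x)}{v(x)}\le C\,\frac{u(y)}{v(y)},\qquad x,y\in\Omega\cap B_r(x_0),
\end{equation}
where $x_0\in\partial\Omega$ and $C$ is independent of $u$, $v$, $x_0$ and $r$. For harmonic functions it was proved in Lipschitz domains by Ancona, Dahlberg and Wu \cite{An,Da,Wu}, in non-tangentially accessible (NTA) domains by Jerison and Kenig \cite{JK}, and in uniform domains by Aikawa \cite{Ai}.

For $p\ne2$ much less is known. The inequality holds in $C^{1,1}$ domains \cite{AKSZ} and in planar quasidisks \cite{BL}. The deepest results are those of Lewis and Nystr\"om \cite{LN07,LN10}, who treated Lipschitz domains for $1<p<\infty$; Reifenberg flat boundaries are covered in \cite{LLN,LN18}. For the infinity Laplacian, \eqref{BHI} was obtained by Bhattacharya in $C^2$ domains \cite{Bh} and by Lewis and Nystr\"om in planar quasidisks \cite{LN08}. As far as we know, in dimension $n\ge3$ the problem has remained open in NTA domains for every $p\neq2$, and in Lipschitz domains for $p=\infty$.

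This paper settles both cases. We prove \eqref{BHI} in every uniform domain of $\R^n$, for all $1<p\le\infty$, with a constant that does not deteriorate as $p\to\infty$ (Theorem \ref{thm BHI}). For finite $p$, the equation may be any homogeneous monotone equation of $p$-Laplace type with measurable coefficients. The geometry only enters at the very end. In an \emph{arbitrary} open set $\Omega$, and for every $\sigma>0$, we show that
\begin{equation}\label{intro quotient}
\sup_{\Omega\cap B_1}\frac uv\le C\Big(\int_{\Omega\cap B_2}u^{\sigma}\Big)^{1/\sigma}\Big(\int_{\Omega\cap B_2}v^{-\sigma}\Big)^{1/\sigma}
\end{equation}
whenever $u$ vanishes on $\partial\Omega\cap B_2$ (Theorem \ref{thm quotient}).

The linear and the nonlinear theories have followed different routes. In the linear one, the box method of Bass and Burdzy \cite{BB} (see also \cite{Ai}) and the iteration of De Silva and Savin \cite{DS} need very little from the boundary, but they use that $u-cv$ is again a solution. In the nonlinear one, Lewis and Nystr\"om recover a linear equation for differences from the non-degeneracy estimate $|Du|\approx u/\dist(\cdot,\partial\Omega)$. That estimate is not available in a general NTA domain, where critical points may accumulate at the boundary. For $p=\infty$ the linearized equation is degenerate even where $Du\ne0$, and the recent interior regularity theorems \cite{Xu,OA} do not change this. Our proof uses no equation for $u-v$ and no lower bound on the gradient.

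\medskip

Our argument has a parallel in the work of Rossi, Teixeira and Urbano \cite{RTU} on the infinity obstacle problem. Following \cite{CKS}, they control the growth of a nonnegative solution at its zero set through a recursion for dyadic suprema. At each step the solution is divided by the current supremum, the term that perturbs the homogeneous problem becomes negligible, and the homogeneous theory closes the step. We run such a recursion with the power of the distance replaced by the second solution $v$, that is, for the suprema of $u/\max\{v,2^{-j}\}$. After renormalization, both functions lie between $0$ and $1$ wherever they are in the wrong order, and this set has small measure. What becomes negligible is now the influence of the lateral boundary. As in \cite{RTU}, we also reach the infinity Laplacian by way of a gradient bound that is uniform in $p$.

\medskip

Section \ref{S comparison} supplies the tool that closes each step: a comparison principle on sets of small measure, with no assumption on the lateral boundary and with an explicit error. It combines a familiar device, the convex or concave change of unknown that makes a sub- or supersolution strict (see, \textit{e.g.}, \cite{JLM}), with the truncation method of Stampacchia \cite{St}. The error decays only like a power. This suffices because, in contrast with the doubly exponential levels of \cite{Ai}, our levels are merely halved at each step. In section \ref{S growth} we carry out the recursion and derive \eqref{intro quotient}, \eqref{BHI}, and a global version for John domains. An explicit example in the appendix shows that some integrability of $1/v$ is needed.

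\section{A localized comparison principle, uniform as $p\to\infty$}\label{S comparison}

Fix $n\ge2$, $p_0>1$ and $\Lambda\ge1$, and let $p_0\le p\le\infty$. For $p<\infty$ we consider the equation
\begin{equation}\label{eq A}
\mathrm{div}\,\A(x,Du)=0,
\end{equation}
where $\A\colon\R^n\times\R^n\to\R^n$ is measurable in the first variable and continuous in the second. We assume that, for almost every $x$, all $\xi,\zeta\in\R^n$ and all $t>0$,
\begin{gather}
\A(x,\xi)\cdot\xi\ge|\xi|^p,\qquad |\A(x,\xi)|\le\Lambda|\xi|^{p-1},\label{A1}\\
\big(\A(x,\xi)-\A(x,\zeta)\big)\cdot(\xi-\zeta)\ge0,\label{A2}\\
\A(x,t\xi)=t^{p-1}\A(x,\xi).\label{A3}
\end{gather}
Up to a normalization, this includes the unweighted operators of \cite{HKM}. The $p$-Laplacian corresponds to $\A(x,\xi)=|\xi|^{p-2}\xi$, with $\Lambda=1$. A \emph{solution} is a continuous weak solution of \eqref{eq A} of class $W^{1,p}_{\rm loc}$. For $p=\infty$, a \emph{solution} is a continuous viscosity solution of
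$$
\Delta_\infty u=\sum_{i,j=1}^n u_{x_i}u_{x_j}u_{x_ix_j}=0 .
$$
When two solutions appear in one statement, they solve the same equation. Constants are solutions, and so is $au+b$ if $u$ is a solution, $a>0$ and $b\in\R$. The class of equations is invariant under translations and dilations. We write $|E|$ for the Lebesgue measure of $E$.

We shall use two classical facts about the case $p=\infty$, due to Bhattacharya, DiBenedetto and Manfredi \cite{BDM} and to Jensen \cite{J}. Infinity harmonic functions are locally Lipschitz. Moreover, let $U$ be a bounded open set and let $h$ be Lipschitz in $\overline U$ and infinity harmonic in $U$. Then the $q$-harmonic functions $h_q\in C(\overline U)$, $q>n$, that agree with $h$ on $\partial U$ converge uniformly to $h$ as $q\to\infty$.

In the next theorem, the two solutions are ordered only on the part of $\partial U$ that lies inside the ball.

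\begin{theorem}[Localized comparison]\label{thm comparison}
Let $U\subset B_r$ be open and let $u,v$ be solutions in $U$, with $0\le u,v\le1$ and
\begin{equation}\label{order}
\limsup_{U\ni x\to y}\,(u-v)(x)\le0,\qquad\forall\,y\in\partial U\cap B_r.
\end{equation}
Then, for every $0<\rho<r$,
\begin{equation}\label{comparison}
u\le v+C_0\left(\frac{|U|^{1/n}}{\rho}\right)^{1/3}\quad\text{in }U\cap B_{r-\rho},
\end{equation}
where $C_0$ depends only on $n$, $p_0$ and $\Lambda$.
\end{theorem}

\begin{proof}
We may assume that $U\neq\emptyset$ and that
$$
\eta:=\big(|U|^{1/n}/\rho\big)^{1/3}\le\tfrac14,
$$
since otherwise \eqref{comparison} holds with $C_0=4$. Suppose first that $p<\infty$. We omit the variable $x$ in $\A$.

\smallskip

\textit{Step 1: the test function.} For $0\le t\le1$, put
$$
f(t)=t+\eta t^2,\qquad g(t)=t-\eta t^2 .
$$
The derivatives $f'$ and $g'$ take values in $[\frac12,\frac32]$, and
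\begin{equation}\label{fg}
\frac{f''}{(f')^2}\ge\frac\eta2,\qquad -\frac{g''}{(g')^2}\ge\frac\eta2 .
\end{equation}
Let $\psi(x)=(|x|-r+\rho)_+/\rho$, so that $\psi=0$ in $B_{r-\rho}$, $\psi=1$ on $\partial B_r$ and $|D\psi|\le1/\rho$. Define, in $U$,
$$
w=f(u)-g(v)-\psi .
$$
Then
\begin{equation}\label{w}
u-v-\psi\le w\le u-v-\psi+2\eta .
\end{equation}
The upper limit of $u-v-\psi$ is nonpositive at every point of $\partial U$: inside $B_r$ by \eqref{order}, and on $\partial B_r$ because $u-v\le1$. Hence, for $k\ge3\eta$, the set
$$
E_k=\{x\in U: w(x)>k\}
$$
has compact closure in $U$. The function $\varphi=(w-k)_+$ therefore belongs to $W^{1,p}(U)$, has compact support in $U$, and satisfies $0\le\varphi\le1$.

\smallskip

\textit{Step 2: a gradient bound on $E_k$.} Write $\xi=f'(u)Du$ and $\zeta=g'(v)Dv$. We test the equation for $u$ with $f'(u)^{p-1}\varphi^p$. By \eqref{A3},
$$
f'(u)^{p-1}\A(Du)=\A(\xi),\qquad f'(u)^{p}\,\A(Du)\cdot Du=\A(\xi)\cdot\xi ,
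$$
and so \eqref{A1} and \eqref{fg} give
$$
\int\A(\xi)\cdot D(\varphi^p)=-(p-1)\int\frac{f''(u)}{f'(u)^2}\,\varphi^p\,\A(\xi)\cdot\xi\le-\frac{(p-1)\eta}{2}\int\varphi^p|\xi|^p .
$$
In the same way, testing the equation for $v$ with $g'(v)^{p-1}\varphi^p$,
$$
\int\A(\zeta)\cdot D(\varphi^p)\ge\frac{(p-1)\eta}{2}\int\varphi^p|\zeta|^p .
$$
We subtract and use that $D(\varphi^p)=p\,\varphi^{p-1}(\xi-\zeta-D\psi)$. With $G=\max\{|\xi|,|\zeta|\}$, we find
\begin{align*}
\frac{(p-1)\eta}{2}\int(\varphi G)^p
&\le p\int\varphi^{p-1}\big(\A(\xi)-\A(\zeta)\big)\cdot\big(D\psi-(\xi-\zeta)\big)\\
&\le p\int\varphi^{p-1}\big(\A(\xi)-\A(\zeta)\big)\cdot D\psi\\
&\le\frac{2p\Lambda}{\rho}\int(\varphi G)^{p-1},
\end{align*}
by \eqref{A2} and then \eqref{A1}. Set
$$
N=\frac{4p_0\Lambda}{(p_0-1)\,\eta\rho}.
$$
Since $p/(p-1)\le p_0/(p_0-1)$, we have $\int(\varphi G)^p\le N\int_{E_k}(\varphi G)^{p-1}$. Two applications of H\"older's inequality yield
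\begin{equation}\label{gradient}
\|\varphi G\|_{L^p}\le N|E_k|^{1/p}\qquad\text{and}\qquad\int\varphi G\le N|E_k| .
\end{equation}
The exponent $p$ no longer appears in the second inequality.

\smallskip

\textit{Step 3: the pointwise bound.} We have $|D(\varphi^2)|\le4\varphi G+2\varphi/\rho$ and $2/\rho\le N$. By \eqref{gradient} and Sobolev's inequality in $W^{1,1}$,
$$
\int\varphi^2\le|E_k|^{1/n}\int|D(\varphi^2)|\le5N|E_k|^{1+1/n}.
$$
Consequently,
\begin{equation}\label{levels}
(h-k)^2|E_h|\le5N|E_k|^{1+1/n},\qquad h>k\ge3\eta .
\end{equation}
Define $b>0$ by $b^2=4^{n+1}\cdot5N|U|^{1/n}$ and let $k_i=3\eta+b(1-2^{-i})$. We claim that $|E_{k_i}|\le4^{-ni}|U|$ for all $i\ge0$. This is clear for $i=0$. If it holds for $i$, then \eqref{levels} gives
$$
|E_{k_{i+1}}|\le\frac{4^{i+1}\cdot5N}{b^2}\;4^{-i}|U|^{1/n}\;4^{-ni}|U|=4^{-n(i+1)}|U| .
$$
Letting $i\to\infty$, and recalling that $w$ is continuous, we get $w\le3\eta+b$ in $U$. By the choice of $\eta$,
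$$
b^2=C\,\frac{|U|^{1/n}}{\eta\rho}=C\eta^2,\qquad C=C(n,p_0,\Lambda).
$$
In $U\cap B_{r-\rho}$ we have $u-v\le w$, by \eqref{w}, and \eqref{comparison} follows.

\smallskip

\textit{Step 4: the case $p=\infty$.} Fix $0<\epsilon<\min\{\rho,1\}$ and let
$$
U'=\{x\in U\cap B_{r-\epsilon}: u(x)-v(x)>\epsilon\}.
$$
By \eqref{order}, the closure of $U'$ is a compact subset of $U$. Thus $u$ and $v$ are Lipschitz in $\overline{U'}$, and $u-v=\epsilon$ on $\partial U'\cap B_{r-\epsilon}$. For $q>n$, let $u_q$ and $v_q$ be the $q$-harmonic functions in $U'$ with the boundary values of $u$ and $v$. They take values in $[0,1]$. The case already proved, with $p_0=2$ and $\Lambda=1$, applies to $u_q/2$ and $(v_q+\epsilon)/2$ in $U'\subset B_{r-\epsilon}$. It gives
$$
u_q\le v_q+\epsilon+C(n)\left(\frac{|U|^{1/n}}{\rho-\epsilon}\right)^{1/3}\quad\text{in }U'\cap B_{r-\rho}.
$$
Letting $q\to\infty$, we obtain the same inequality for $u$ and $v$. It holds trivially in the rest of $U\cap B_{r-\rho}$, and we conclude by letting $\epsilon\to0$.
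\end{proof}

\begin{remark}
{\rm The term $(\A(\xi)-\A(\zeta))\cdot(\xi-\zeta)$, from which one would normally extract an elliptic equation for $u-v$, was simply discarded in Step 2. All the coercivity comes from the change of unknowns, at the cost of an error of order $\eta$. For this reason critical points of $u$ and $v$ play no role, and the constant is stable as $p\to\infty$.}
\end{remark}

\section{Growth at the zero set and the boundary Harnack inequality}\label{S growth}

We now apply Theorem \ref{thm comparison} at every dyadic level of a solution. Throughout this section $p_0\le p\le\infty$, and no constant depends on $p$ other than through $p_0$. We say that $u$ \emph{vanishes} on a set $\Gamma\subset\partial\Omega$ if $u(x)\to0$ as $\Omega\ni x\to y$, for every $y\in\Gamma$.

The first step is an upper bound of Carleson type. For fixed finite $p$ it is classical; see \cite{AS} for its use in John domains. We include a proof, by a recursion of the same form as the one in \cite{RTU}, because we need the constant to be uniform in $p$.

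\begin{lemma}\label{lem sup}
Let $\Omega\subset B_2$ be open, let $\sigma>0$, and let $u\ge0$ be a solution in $\Omega$ that vanishes on $\partial\Omega\cap B_2$. Then
$$
\sup_{\Omega\cap B_{3/2}}u\le C\Big(\int_\Omega u^\sigma\Big)^{1/\sigma},\qquad C=C(n,p_0,\Lambda,\sigma).
$$
\end{lemma}

\begin{proof}
Extended by zero, $u$ is continuous in $B_2$. We may assume that $\int_\Omega u^\sigma=1$ and that $u\not\equiv0$ in $B_{3/2}$. Put
$$
\tau=2^{-\sigma/n},\qquad r_j=\tfrac74-\tfrac14\tau^j,\qquad \rho_j=r_{j+1}-r_j,\qquad \mathfrak m_j=\sup_{B_{r_j}}u .
$$
The sequence $(\mathfrak m_j)$ is positive and bounded. Apply Theorem \ref{thm comparison} to $u/\mathfrak m_{j+1}$ and the constant $1/4$ in the set
$$
U_j=\{x\in B_{r_{j+1}}: u(x)>\mathfrak m_{j+1}/4\}.
$$
If $|U_j|^{1/n}\le(4C_0)^{-3}\rho_j$, it gives $\mathfrak m_j\le\mathfrak m_{j+1}/2$. Otherwise, Chebyshev's inequality gives
$$
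\mathfrak m_j\le\mathfrak m_{j+1}\le4|U_j|^{-1/\sigma}\le C\rho_j^{-n/\sigma}\le C_1\,2^j .
$$
In both cases
$$
2^{-j}\mathfrak m_j\le\max\big\{C_1,\ 2^{-(j+1)}\mathfrak m_{j+1}\big\}.
$$
Since $2^{-j}\mathfrak m_j\to0$, we conclude that $\mathfrak m_0\le C_1$.
\end{proof}

The next theorem measures the growth of $u$ against a second solution. It makes no assumption on the open set, and $v$ need not vanish anywhere on the boundary.

\begin{theorem}[Quotient estimate]\label{thm quotient}
Let $\Omega\subset\R^n$ be open, $x_0\in\R^n$, $r>0$ and $\sigma>0$. Let $u\ge0$ and $v>0$ be solutions in $\Omega\cap B_{2r}(x_0)$, and assume that $u$ vanishes on $\partial\Omega\cap B_{2r}(x_0)$. Then
$$
\sup_{\Omega\cap B_r(x_0)}\frac uv\le C\left(\frac1{r^n}\int_{\Omega\cap B_{2r}(x_0)}u^\sigma\right)^{1/\sigma}\left(\frac1{r^n}\int_{\Omega\cap B_{2r}(x_0)}v^{-\sigma}\right)^{1/\sigma},
$$
where $C$ depends only on $n$, $p_0$, $\Lambda$ and $\sigma$.
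\end{theorem}

\begin{proof}
We may take $x_0=0$, $r=1$ and $\Omega\subset B_2$. We may also assume that $u\not\equiv0$ in $\Omega\cap B_1$ and that both integrals are finite. After multiplying $u$ and $v$ by positive constants, both integrals equal $1$. In particular,
\begin{equation}\label{thin}
|\{x\in\Omega: v(x)<t\}|\le t^\sigma,\qquad\forall\,t>0 .
\end{equation}
Put
$$
\tau=2^{-\sigma/(4n)},\qquad r_j=1+\tfrac12\tau^j,\qquad\rho_j=r_j-r_{j+1}=\tfrac12(1-\tau)\tau^j,
$$
and define
$$
\mathfrak s_j=\sup_{\Omega\cap B_{r_j}}\frac{u}{\max\{v,2^{-j}\}},\qquad j=0,1,2,\dots
$$
By Lemma \ref{lem sup}, these positive numbers are finite and $\mathfrak s_0\le C$. We claim that
\begin{equation}\label{recursion}
\mathfrak s_{j+1}\le(1+C\tau^j)\,\mathfrak s_j .
\end{equation}

Consider the renormalized solutions
$$
u_j=\frac{2^ju}{\mathfrak s_j},\qquad v_j=2^jv,
$$
and the open set where they are in the wrong order,
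$$
U_j=\{x\in\Omega\cap B_{r_j}: u_j(x)>v_j(x)\}.
$$
By the definition of $\mathfrak s_j$, we have $u_j\le\max\{v_j,1\}$ in $\Omega\cap B_{r_j}$. Therefore
\begin{equation}\label{trapped}
0<v_j<u_j\le1\quad\text{in }U_j .
\end{equation}
In particular $v<2^{-j}$ in $U_j$, so that \eqref{thin} gives
$$
|U_j|^{1/n}\le2^{-j\sigma/n}=\tau^{4j}.
$$
Now let $y\in\partial U_j\cap B_{r_j}$. Either $y\in\Omega$, and then $u_j(y)=v_j(y)$, or $y\in\partial\Omega$, and then $u_j\to0$ at $y$ while $v_j>0$. Thus \eqref{order} holds. In view of \eqref{trapped}, Theorem \ref{thm comparison} applies and yields
$$
u_j\le v_j+C_0\left(\frac{\tau^{4j}}{\rho_j}\right)^{1/3}=v_j+C_2\,\tau^j
$$
in $U_j\cap B_{r_{j+1}}$. The same inequality is trivial in the rest of $\Omega\cap B_{r_{j+1}}$. Undoing the renormalization, we find that, in $\Omega\cap B_{r_{j+1}}$,
$$
u\le\mathfrak s_j\big(v+C_2\,\tau^j2^{-j}\big)\le\mathfrak s_j\,(1+2C_2\tau^j)\max\{v,2^{-(j+1)}\}.
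$$
This proves \eqref{recursion}.

Since $\sum_j\tau^j<\infty$, it follows that $\mathfrak s_j\le C$ for all $j$. Hence $u\le C\max\{v,2^{-j}\}$ in $\Omega\cap B_1$, and it remains to let $j\to\infty$.
\end{proof}

\begin{remark}\label{rem log}
{\rm If $u$ is bounded, then $u/v$ is still bounded in $\Omega\cap B_1$ under the weaker assumption that $(\log^+(1/v))^q$ is integrable in $\Omega\cap B_2$ for some $q>4n$. Indeed, in that case $|U_j|\le C(j+1)^{-q}$. Taking $\rho_j$ proportional to $(j+1)^{-q/(4n)}$, we get \eqref{recursion} with the summable error $C(j+1)^{-q/(4n)}$. The appendix shows that the statement is false for $q<1$.}
\end{remark}

To estimate the two integrals in Theorem \ref{thm quotient} we need the interior Harnack inequality, with a constant that is uniform in $p$. It is well known, and for finite $p$ it follows from Theorem \ref{thm quotient} by Moser's argument \cite{Mo}.

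\begin{corollary}\label{cor chain}
Let $v$ be a positive solution in an open set $U\ne\R^n$, and let $\gamma\subset U$ be a rectifiable curve from $x$ to $y$. Then
\begin{equation}\label{chain}
\left|\log\frac{v(x)}{v(y)}\right|\le C\left(1+\int_\gamma\frac{ds}{\dist(\cdot,\partial U)}\right),\qquad C=C(n,p_0,\Lambda).
\end{equation}
\end{corollary}

\begin{proof}
We first show that a positive solution in $B_{4r}$ satisfies
\begin{equation}\label{harnack}
\sup_{B_r}v\le C\inf_{B_r}v .
\end{equation}
For $p=\infty$ this is the Harnack inequality of Lindqvist and Manfredi \cite{LM}. For $p<\infty$, test the equation with $\chi^pv^{1-p}$, where $\chi\ge0$ is a cut-off function. By \eqref{A1} and H\"older's inequality,
$$
\|\chi\,D\log v\|_{L^p}\le\frac{p\Lambda}{p-1}\,\|D\chi\|_{L^p}.
$$
Hence the mean of $|D\log v|$ over any ball of radius $s$ contained in $B_{2r}$ is at most $C/s$. By the inequalities of Poincar\'e and John--Nirenberg, there is $\sigma=\sigma(n,p_0,\Lambda)>0$ such that
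$$
\int_{B_{2r}}v^\sigma\int_{B_{2r}}v^{-\sigma}\le Cr^{2n}.
$$
Theorem \ref{thm quotient}, applied with $\Omega=B_{4r}$ to the pairs $(v,1)$ and $(1,v)$, now gives \eqref{harnack}.

Next, starting from $z=x$, follow $\gamma$ until it first leaves the ball of centre $z$ and radius $\dist(z,\partial U)/8$, and repeat from the exit point. Every piece but the last contributes at least $1/9$ to the integral in \eqref{chain}. On each piece the oscillation of $\log v$ is bounded, by \eqref{harnack}. Summing over the pieces gives \eqref{chain}.
\end{proof}

We also need the standard fact that porous sets have thin neighbourhoods.

\begin{lemma}\label{lem porous}
Let $K\ge1$ and let $\Gamma\subset\overline{B_R}$ be a nonempty compact set. Assume that every ball $B_s(y)$, with $y\in\Gamma$ and $0<s\le1$, contains a ball of radius $s/(4K)$ disjoint from $\Gamma$. Then there are $\theta=\theta(n,K)>0$ and $C=C(n,K,R)$ such that
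$$
\int_{B_R}\dist(x,\Gamma)^{-\theta}\,dx\le C .
$$
\end{lemma}\begin{proof}
Let $Q$ be a closed dyadic cube of side $s\le1$ and centre $c$. Then $Q$ contains a ball of radius $s/(16K)$ disjoint from $\Gamma$. This is clear if $\Gamma$ misses $B_{s/4}(c)$; otherwise, apply the hypothesis to $B_{s/4}(y)$, with $y\in\Gamma\cap B_{s/4}(c)$. Fix an integer $m$ with $2^m>16K\sqrt n$. Then at least one of the $2^{mn}$ dyadic subcubes of $Q$ of side $2^{-m}s$ misses $\Gamma$.

By induction, $\Gamma$ is covered by $C(2^{mn}-1)^k$ cubes of side $2^{-mk}$. The concentric cubes of triple side cover the set where $\dist(\cdot,\Gamma)<2^{-mk}$, whose measure is therefore at most $C(1-2^{-mn})^k$. Defining $\theta$ by $2^{-2m\theta}=1-2^{-mn}$, we get $|\{\dist(\cdot,\Gamma)<t\}|\le Ct^{2\theta}$ for $0<t\le1$, and the lemma follows.
\end{proof}

From now on $\Omega\ne\R^n$ is a domain and $\delta(x)=\dist(x,\partial\Omega)$. Recall that $\Omega$ is \emph{$K$-uniform}, with $K\ge1$, if any two points of $\Omega$ are the endpoints of a curve $\gamma\colon[0,l]\to\Omega$, parametrized by arc length, such that
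\begin{equation}\label{uniform}
l\le K|\gamma(0)-\gamma(l)|\qquad\text{and}\qquad\min\{t,l-t\}\le K\delta(\gamma(t)),\quad0\le t\le l .
\end{equation}
Bounded Lipschitz domains and bounded NTA domains are uniform. The definition imposes no thickness condition on the complement. We can now prove the inequality announced in the introduction.

\begin{theorem}[Boundary Harnack inequality]\label{thm BHI}
Let $p_0\le p\le\infty$, let $\Omega\subset\R^n$ be a $K$-uniform domain, $x_0\in\partial\Omega$ and $0<r<\diam(\Omega)/(16K)$. Let $u$ and $v$ be positive solutions in $\Omega\cap B_{8Kr}(x_0)$ that vanish on $\partial\Omega\cap B_{2r}(x_0)$. Then
$$
\frac{u(x)}{v(x)}\le C\,\frac{u(y)}{v(y)},\qquad\forall\,x,y\in\Omega\cap B_r(x_0),
$$
where $C$ depends only on $n$, $p_0$, $\Lambda$ and $K$.
\end{theorem}

\begin{proof}
Take $x_0=0$ and $r=1$, so that $\Omega\not\subset B_{8K}$. Let $\Gamma=\partial\Omega\cap\overline{B_4}$, and note that $\delta=\dist(\cdot,\Gamma)$ in $\Omega\cap B_2$.

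Given $y\in\Gamma$ and $0<s\le1$, join a point of $\Omega\cap B_{s/4}(y)$ to a point of $\Omega\setminus B_s(y)$ by a curve satisfying \eqref{uniform}. It meets $\partial B_{s/2}(y)$ at a point $z$ that splits it into two arcs of length at least $s/4$. Therefore
\begin{equation}\label{corkscrew}
B_{s/(4K)}(z)\subset\Omega\cap B_s(y).
\end{equation}
By Lemma \ref{lem porous},
\begin{equation}\label{integrable}
\int_{\Omega\cap B_2}\delta^{-\theta}\le C .
\end{equation}
Let $a$ be the point $z$ that corresponds to $y=0$ and $s=1$. Thus $|a|=1/2$ and $\delta(a)\ge1/(4K)$. We normalize the solutions so that $u(a)=v(a)=1$.

Join $x\in\Omega\cap B_2$ to $a$ by a curve $\gamma$ satisfying \eqref{uniform}. Its length is less than $4K$, so it stays in $B_{2+2K}\subset B_{4K}$. There, the distance to the boundary of $\Omega\cap B_{8K}$ equals $\delta$. For $0\le t\le l/2$,
\begin{equation}\label{along}
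\delta(\gamma(t))\ge\max\Big\{\frac tK,\ \delta(x)-t\Big\}\ge\frac{t+\delta(x)}{3K},
\end{equation}
and a symmetric bound holds on the other half of the curve. Hence
$$
\int_\gamma\frac{ds}{\delta}\le3K\log\Big(1+\frac{2K}{\delta(x)}\Big)+3K\log\Big(1+\frac{2K}{\delta(a)}\Big).
$$
Since $\delta(x)<2$, Corollary \ref{cor chain} provides $\beta=\beta(n,p_0,\Lambda,K)>0$ such that
\begin{equation}\label{powers}
\Big(\frac{\delta}{4}\Big)^{\beta}\le u,\,v\le\Big(\frac{\delta}{4}\Big)^{-\beta}\quad\text{in }\Omega\cap B_2 .
\end{equation}

Choose $\sigma=\theta/\beta$. By \eqref{integrable} and \eqref{powers}, the integrals of $u^{\pm\sigma}$ and $v^{\pm\sigma}$ over $\Omega\cap B_2$ are bounded by a constant that depends only on $n$, $p_0$, $\Lambda$ and $K$. Theorem \ref{thm quotient}, applied to the pairs $(u,v)$ and $(v,u)$, gives
$$
C^{-1}\le\frac uv\le C\quad\text{in }\Omega\cap B_1,
$$
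and the proof is complete.
\end{proof}

Because the constant does not depend on the radius, the theorem also determines the growth at infinity.

\begin{corollary}
Let $\Omega$ be an unbounded $K$-uniform domain, and let $u$ and $v$ be positive solutions in $\Omega$ that vanish on $\partial\Omega$. Then
$$
\sup_\Omega\frac uv\le C\inf_\Omega\frac uv,\qquad C=C(n,p_0,\Lambda,K).
$$
In particular, if $\Omega$ is a cone, all positive homogeneous solutions that vanish on $\partial\Omega$ have the same degree.
\end{corollary}

\begin{proof}
Let $r\to\infty$ in Theorem \ref{thm BHI}. For the last assertion, note that a positive homogeneous function that is bounded above and away from zero has degree zero.
\end{proof}

If scale invariance is not required, the second endpoint of the curves may be kept fixed. A domain $\Omega$ is a \emph{$K$-John domain} with centre $x_*$ if every $x\in\Omega$ can be joined to $x_*$ by a curve $\gamma\subset\Omega$, parametrized by arc length from $x$, along which $t\le K\delta(\gamma(t))$. The next result extends to all $1<p\le\infty$ a global principle that is known for harmonic functions \cite{BB}.

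\begin{corollary}
Let $\Omega$ be a $K$-John domain with centre $x_*$, let $V\subset\R^n$ be open, and let $F\subset V$ be compact. There is a constant $C$, depending only on $n$, $p_0$, $\Lambda$, $K$ and $\dist(F,\R^n\setminus V)/\delta(x_*)$, such that
$$
C^{-1}\,\frac{u(x_*)}{v(x_*)}\le\frac{u(x)}{v(x)}\le C\,\frac{u(x_*)}{v(x_*)},\qquad\forall\,x\in F\cap\Omega,
$$
for all positive solutions $u,v$ in $\Omega$ that vanish on $V\cap\partial\Omega$.
\end{corollary}

\begin{proof}
We may assume that $x_*=0$, $\delta(0)=1$ and $u(0)=v(0)=1$. The John curves then have length at most $K$, so that $\Omega\subset B_K$. They satisfy \eqref{along} along their whole length, and Corollary \ref{cor chain} gives
$$
\Big(\frac{\delta}{2K}\Big)^{\beta}\le u,\,v\le\Big(\frac{\delta}{2K}\Big)^{-\beta}\quad\text{in }\Omega .
$$
If $y\in\partial\Omega$ and $0<s\le1$, the John curve from a point of $\Omega\cap B_{s/4}(y)$ crosses $\partial B_{s/2}(y)$ at a point $z$ for which \eqref{corkscrew} holds. By Lemma \ref{lem porous}, with $\Gamma=\partial\Omega$, the integrals of $u^{\pm\sigma}$ and $v^{\pm\sigma}$ over $\Omega$ are bounded for $\sigma=\theta/\beta$. Now apply Theorem \ref{thm quotient} to $(u,v)$ and $(v,u)$ in the balls $B_{2r}(x)$, where $x\in F\cap\Omega$ and $2r=\min\{1,\dist(F,\R^n\setminus V)\}$.
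\end{proof}

We end with a limitation of the method. In Lipschitz domains, and for the $p$-Laplacian with $p<\infty$, the quotient $u/v$ is also H\"older continuous up to the boundary \cite{LN10}. We do not obtain this in uniform domains. The usual derivation applies the boundary Harnack inequality to $u-cv$, which is not a solution when $p\ne2$, and Theorem \ref{thm comparison} gives no strict separation between two ordered solutions.

\bigskip

\begin{center}
{\sc Appendix: An explicit example in a slab}
\end{center}

\medskip

We construct, for every $1<p\le\infty$, two bounded $p$-harmonic functions that vanish on the boundary of an open set and whose quotient is unbounded. Let $\kappa=1/(p-1)$, with $\kappa=0$ if $p=\infty$, and look for positive solutions of the form
$$
h(x)=e^{x_1}\Phi(x_2).
$$
For finite $p$, the equation $|Dh|^2\Delta h+(p-2)\Delta_\infty h=0$ becomes, in terms of $z=\Phi'/\Phi$,
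$$
(\kappa+z^2)\,z'+(1+z^2)^2=0 .
$$
The substitution $z=-\tan\vartheta$, with $|\vartheta|<\pi/2$, leads to the parametric solution
$$
t=\int_0^\vartheta(\kappa\cos^2s+\sin^2s)\,ds,\qquad\Phi(t)=\cos\vartheta\,\exp\Big(\frac{1-\kappa}{2}\sin^2\vartheta\Big).
$$
It is defined for $|t|<T:=\pi(1+\kappa)/4$, satisfies $0<\Phi\le1$, and vanishes linearly at $\pm T$. For $p=2$ we recover $\Phi(t)=\cos t$. As $p\to\infty$ the functions $h$ converge locally uniformly, so the formula with $\kappa=0$ defines an infinity harmonic function. Its profile near $t=0$ is $1-\frac14|3t|^{4/3}+o(|t|^{4/3})$, with the familiar exponent of Aronsson's example.

Now let $\Omega$ be the union of the disjoint slabs
$$
S_k=\{x\in\R^n: 2T\,2^{-k}<x_2<4T\,2^{-k}\},\qquad k\ge1,
$$
and define, in $S_k$,
$$
u(x)=e^{2^k(x_1-2)}\,\Phi(2^kx_2-3T),\qquad v(x)=e^{-2^k(x_1+2)}\,\Phi(2^kx_2-3T).
$$
Both functions are $p$-harmonic in $\Omega$ and take values in $(0,1]$ in $\Omega\cap B_2$. They vanish on $\partial\Omega\cap B_2$, including its part in the hyperplane $\{x_2=0\}$. Nevertheless,
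$$
\frac uv=e^{2^{k+1}x_1}\quad\text{in }S_k,
$$
so that $u/v$ is unbounded in $\Omega\cap B_1$. On the other hand,
$$
\int_{S_k\cap B_2}|\log v|^q\le C\,2^{-k(1-q)},
$$
and $|\log v|^q$ is integrable in $\Omega\cap B_2$ for every $0<q<1$. Hence the integrability of $v^{-\sigma}$ in Theorem \ref{thm quotient} cannot be dropped, and the condition on $q$ in Remark \ref{rem log} cannot be relaxed to any $q<1$.

\end{document}
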